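\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mN}{\mathbb{N}}
\newcommand{\calK}{{\cal K}}
\newcommand{\calO}{{\cal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\thet}{\vartheta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\par\medskip}

\begin{document}

\title{Non-integrable Hamiltonians\\ with a convergent normal form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Eliasson asked whether a non-integrable real-analytic Hamiltonian can have a convergent Birkhoff normal form. We show that near an elliptic singular point this happens for any number $n\ge2$ of degrees of freedom and any nonzero frequencies, whether Diophantine, Liouville or resonant. Our Hamiltonians have a convergent normal form which depends only on the actions, while their only analytic first integrals are functions of the energy. Hence every normalizing transformation diverges. For $n\ge3$ we also exclude additional integrals of class $C^2$.
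\end{abstract}

\section{Introduction}

Let the origin be an elliptic singular point of a real-analytic Hamiltonian system:
\begin{equation}
\label{ham}
  \dot x = \partial_y H, \quad \dot y = -\partial_x H, \qquad
  H = H_2 + O_3(x,y), \quad H_2 = \la\omega,I\ra .
\end{equation}
Here $x,y\in\mR^n$, and $I_l=(x_l^2+y_l^2)/2$ are the actions. Throughout the paper $n\ge2$ and all the frequencies $\omega_l$ are nonzero.

Birkhoff \cite{Birk} showed that a formal canonical change of variables turns $H$ into a series $N$ with $\{N,H_2\}=0$, a normal form. If $\omega$ is nonresonant, $N$ is unique and depends only on $I$. Convergence of the normalization then implies complete integrability, and the converse is also true \cite{Vey,Ito,Zung}. Generically the normalization diverges \cite{Sie}.

Two questions on the series $N$ itself go back to Eliasson (see \cite{PM,EFK,LS}):
\smallskip

(i) can $N$ diverge?

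(ii) can $N$ converge when $H$ is not integrable?
\smallskip

Question (i) is settled. Examples were found in \cite{Gong,Fayad}, and divergence is generic for any nonresonant $\omega$ \cite{PM,Krik}. This paper is about question (ii).

In some cases convergence of $N$ does force convergence of the normalization. By the Bruno--R\"ussmann theorem \cite{Bruno,Russ} this is so if $N$ is a function of $H_2$ and $\omega$ satisfies the Bruno condition. De la Llave and Saprykina \cite{LS} found another such class of normal forms near invariant tori. Krikorian \cite{Krik} proved for twist maps that convergence of $N$ makes the complement of the KAM curves abnormally small.

Our starting point is Treschev's paper \cite{Tre}. It proves the Bruno--R\"ussmann theorem for $N=H_2$ by continuous averaging, with resonances allowed. At a resonance of codimension one it normalizes any analytic Hamiltonian up to an exponentially small remainder. It also remarks, without an example, that the normalization may diverge when the normal form converges.

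Examples of this kind are known in neighboring settings. For complex Hamiltonians they are easy to produce. For area-preserving maps with Liouville rotation numbers they come from Berger's pseudo-rotations \cite{Ber}. The closest result is due to Farr\'e and Fayad \cite{FF}, who answered question (ii) near Lagrangian invariant tori. To the best of our knowledge, there was no example of a real system (\ref{ham}) with a Diophantine frequency vector.

We prove that {\it for every $n\ge2$ and every $\omega$ there is a real-analytic Hamiltonian (\ref{ham}) which has a convergent normal form $N(I)$ and no analytic first integrals except functions of $H$}. In particular, the exponentially small remainder of \cite{Tre} cannot always be removed, even if the normal form converges and there are no small divisors.

The difficulty comes from reality. A real perturbation of $N(I)$ contains the harmonics $k$ and $-k$ together. Their product contributes to the normal form a term with a pole on the resonance $\la k,\partial_I N\ra=0$, and such poles make the normal form diverge. We use resonances which split into two complex conjugate components. The harmonic $k$ is placed on one of them and the harmonic $-k$ on the other. A model is the real symmetric matrix
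$$
  \begin{pmatrix} t^2-\delta^2 & 2\delta t\\ 2\delta t & \delta^2-t^2\end{pmatrix}.
$$
Its eigenvalues $\pm(t^2+\delta^2)$ are polynomials in $t$, but its eigenprojections have poles at $t=\pm i\delta$.

In Section \ref{sec:basic} we construct a nonlinear analog of this model: a family of canonical maps $\Phi_t$ with infinitely many prescribed poles. The method is a version of the dressing procedure of Zakharov and Shabat \cite{ZS}. Canonical maps with poles in a parameter also appear in the twistor constructions of Penrose and Hitchin \cite{Pen,Hit}. As in \cite{FF,Fayad}, the parameter is then replaced by a first integral. In our case this is the energy.

In Section \ref{sec:nf} we compute the normal form (Theorem \ref{theo:formal}). Section \ref{sec:main} contains the main results. Theorem \ref{theo:main} is the statement announced above. Its examples are even $C^\infty$ conjugate to their normal form. (For other analytic systems which are smoothly but not analytically integrable see \cite{BT,GZ}.) For $n\ge3$ and nonresonant $\omega$ there are non-integrable examples with the polynomial normal form $H_2+I_1I_n^2$ (Corollary \ref{cor:poly}). Theorem \ref{theo:moduli} gives a functional family of convergent normal forms, each shared by a continuum of analytically non-equivalent Hamiltonians. Theorem \ref{theo:C2} shows that for $n\ge3$ convergence of $N$ does not even provide one additional $C^2$ integral.

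The normal forms in our examples have a degenerate Hessian at $I=0$, and the origin is Lyapunov stable. We claim nothing about normal forms with a nondegenerate Hessian.

The proofs are in Sections \ref{sec:proof1} and \ref{sec:proof2}. Auxiliary lemmas are collected in Section \ref{sec:tech}.

\section{Basic construction}
\label{sec:basic}

For $u=(x,y)\in\mC^{2n}$ we put
$$
  z_l=\frac{y_l+ix_l}{\sqrt2},\quad w_l=\frac{y_l-ix_l}{\sqrt2},\quad
  |u|=\max_l\{|z_l|,|w_l|\},\quad D_\rho=\{|u|<\rho\}.
$$
Then $I_l=z_lw_l$. The overbar always denotes complex conjugation. For $k\in\mR^n$ we write $|k|=\sum|k_l|$. The Hamiltonian vector field $X_F$ and the Poisson bracket are given by
$$
  X_FG=\{F,G\}=i\sum_{l=1}^n\big(\partial_{w_l}F\,\partial_{z_l}G-\partial_{z_l}F\,\partial_{w_l}G\big).
$$
If the functions depend on a parameter $t$, the bracket is computed with $t$ fixed.

\subsection{A class of normal forms}

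\begin{dfn}
A frequency curve is a real-analytic germ $t\mapsto\Omega(t)\in\mR^n$ with $\Omega(0)=\omega$. It is irrational if $\la k,\Omega(t)\ra\not\equiv0$ for every $k\in\mZ^n\setminus\{0\}$.
\end{dfn}

An irrational curve may pass through a resonant vector $\omega$. We fix $R>0$ such that $\Omega$ is holomorphic and bounded for $|t|<2R$. The equation
\begin{equation}
\label{N}
  N=\la\Omega(N),I\ra
\end{equation}
defines a real-analytic germ $N=N_\Omega(I)=\la\omega,I\ra+O_2(I)$. Its gradient is collinear to $\Omega(N)$. Thus the ratios of the frequencies depend only on the energy.

\subsection{Shears}

For $k\in\mZ^n$ consider the monomial and the subspace
$$
  m_k=\prod_{k_l>0}z_l^{k_l}\prod_{k_l<0}w_l^{-k_l},\qquad
  L_k=\{z_l=0\mbox{ if }k_l\ge0,\;\; w_l=0\mbox{ if }k_l<0\}.
$$
The field $X=X_{m_k}$ takes values in $L_k$. Both $m_k$ and $X$ are invariant under translations by vectors from $L_k$. Hence the flow of $X$ is $u\mapsto u+sX(u)$, $s\in\mC$. Since $\{m_k,I\}=-ikm_k$, we have
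\begin{equation}
\label{shear}
  I(u+sX(u))=I(u)-is\,k\,m_k(u).
\end{equation}
Note also that $\overline{m_k(u)}=m_{-k}(\overline u)$.

On the set where all $z_l,w_l$ are nonzero we have $dm_k/m_k=\beta_k$, where
\begin{equation}
\label{beta}
  \beta_\kappa=\sum_{\kappa_l>0}\kappa_l\frac{dz_l}{z_l}-\sum_{\kappa_l<0}\kappa_l\frac{dw_l}{w_l}
  \equiv\sum_{l=1}^n\kappa_l\frac{dz_l}{z_l}\pmod{dI_1,\ldots,dI_n}.
\end{equation}
The form $\beta_\kappa$ is continuous and positively homogeneous in $\kappa\in\mR^n$.

\subsection{The maps $\Phi_t$}

\begin{dfn}
\label{dfn:adm}
A sequence $(k_j,t_j,\eps_j)\in\mZ^n\times\mC\times[0,\infty)$, $j\in\mN$, where $t_j=\tau_j+i\delta_j$, is admissible for $\Omega$ if
\begin{gather}
\label{adm}
  3\le|k_j|\to\infty,\qquad 0<\delta_{j+1}\le\delta_j/2,\qquad \sum_{j\ge1}\eps_j|k_j|^2\le\frac1{32},\\
\label{res}
  |t_j|\le R,\qquad \la k_j,\Omega(t_j)\ra=0.
\end{gather}
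\end{dfn}

We extend such a sequence to negative indices:
$$
  k_{-j}=-k_j,\quad t_{-j}=\overline t_j,\quad \delta_{-j}=\delta_j,\quad \eps_{-j}=\eps_j .
$$
Below the sums over $j$ and $\nu$ are taken over $\mZ\setminus\{0\}$. By (\ref{adm})
\begin{equation}
\label{sep}
  |t_j-t_\nu|\ge\delta_\nu/2\quad(j\ne\nu),\qquad |t-t_\nu|\ge\delta_\nu\quad(t\in\mR).
\end{equation}

Let $X_j$ be the Hamiltonian vector field of $\eps_j\delta_jm_{k_j}$. We define $\xi_j=\xi_j(u)$ and $\Phi_t(u)$ by
\begin{eqnarray}
\label{xi}
  \xi_j&=&u+\sum_{\nu\ne j}\frac{X_\nu(\xi_\nu)}{t_j-t_\nu},\\
\label{Phi}
  \Phi_t(u)&=&u+\sum_\nu\frac{X_\nu(\xi_\nu(u))}{t-t_\nu}.
\end{eqnarray}
Thus $\xi_j$ is the value at $t_j$ of the regular part of $\Phi_t$.

\begin{lem}
\label{lem:xi}
For $u\in D_{3/4}$ system (\ref{xi}) has a unique solution with $|\xi_j|\le1$. The maps $\xi_j$ are holomorphic, $\xi_j(0)=0$, and $\overline{\xi_j(u)}=\xi_{-j}(\overline u)$. Moreover:

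(1) For $t\in\mR$ the map $\Phi_t=\id+O_2$ is real, holomorphic and injective on $D_{3/4}$, and its image contains $D_{1/2}$. It is continuous in $t$ in the uniform norm.

(2) If $\tau_j\to\tau$ along a subsequence, then $\xi_j\to\Phi_\tau$ uniformly along this subsequence.
\end{lem}

{\it Proof}. For $|u|\le1$ both $|X_\nu|$ and $\|DX_\nu\|$ are at most $\eps_\nu\delta_\nu|k_\nu|^2$. Consider the sequences $(\xi_j)$, $|\xi_j|\le1$, with the uniform metric. By (\ref{adm}) and (\ref{sep}) the sum in (\ref{xi}) is bounded by $1/8$ and is Lipschitz with constant $1/8$. The contraction principle gives a unique solution, holomorphic in $u$, with $\|D\xi_j\|\le8/7$. Uniqueness implies the symmetry and the equation $\xi_j(0)=0$.

For real $t$ the series (\ref{Phi}) converges uniformly, $|\Phi_t-\id|\le1/8$, and $\|D\Phi_t-\id\|\le1/7$. This gives (1).

In the difference $\xi_j-\Phi_{\tau_j}$ the term with $\nu\ne j$ is at most $\eps_\nu|k_\nu|^2\min\{3,2\delta_j/\delta_\nu\}$. The term with $\nu=j$ is at most $\eps_j|k_j|^2$. By dominated convergence the difference tends to zero, and (2) follows. \qed

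We put $r_j=m_{k_j}\circ\xi_j$. Then $|r_j|\le1$. The next lemma is the key to the construction.

\begin{lem}
\label{lem:key}
For any real $t$ the map $\Phi_t$ is canonical, and
\begin{equation}
\label{IPhi}
  I(\Phi_t(u))=I(u)-i\sum_j\frac{\eps_j\delta_j\,r_j(u)}{t-t_j}\,k_j .
\end{equation}
\end{lem}

{\it Proof}. Suppose first that only finitely many $\eps_j$ are nonzero. Then $\Phi_t$ is rational in $t\in\mC$, and $\Phi_\infty=\id$. Near $t=t_j$
$$
  \Phi_t=Q_t+\frac{X_j(\xi_j)}{t-t_j},
$$
where $Q_t$ is holomorphic in $t$ and $Q_{t_j}=\xi_j$ by (\ref{xi}). The last term lies in $L_{k_j}$, so $X_j(\Phi_t)=X_j(Q_t)$. Let $\Theta_t$ be the map $\Phi_t$ followed by the flow of $X_j$ for the time $-1/(t-t_j)$:
$$
  \Theta_t=\Phi_t-\frac{X_j(\Phi_t)}{t-t_j}=Q_t+\frac{X_j(\xi_j)-X_j(Q_t)}{t-t_j}.
$$
The numerator vanishes at $t=t_j$. Hence $\Theta_t$ is holomorphic there.

The flow of $X_j$ is canonical, so $\Phi_t^*(dy\wedge dx)=\Theta_t^*(dy\wedge dx)$. Therefore the form $\Phi_t^*(dy\wedge dx)$, which is rational in $t$, has no poles. It coincides with its value $dy\wedge dx$ at infinity.

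Next, $m_{k_j}(\Theta_t)=m_{k_j}(Q_t)$, and by (\ref{shear})
$$
  I(\Phi_t)=I(\Theta_t)-i\,\frac{\eps_j\delta_j\,m_{k_j}(Q_t)}{t-t_j}\,k_j .
$$
Hence the two sides of (\ref{IPhi}) have the same principal parts and the same value at infinity. So they are equal.

In the general case replace $\eps_j$ by zero for $|j|>p$. This changes the contraction (\ref{xi}) by a quantity which tends to zero uniformly as $p\to\infty$. Hence the corresponding maps $\xi_j$ and $\Phi_t$ converge uniformly in $u$, $j$ and $t\in\mR$. Both statements pass to the limit. \qed

\subsection{The Hamiltonian}

We put
\begin{equation}
\label{K}
  K(u,t)=\la\Omega(t),I(u)\ra-i\sum_j\eps_j\delta_j\,\frac{\la k_j,\Omega(t)\ra}{t-t_j}\,r_j(u).
\end{equation}
By (\ref{res}) the fractions have no poles. By the maximum principle they are $O(|k_j|)$ in the disk $|t|<2R$. Hence $K$ is holomorphic in $D_{3/4}\times\{|t|<2R\}$. It is real, and the sum in (\ref{K}) is $O_3(u)$. By Lemma \ref{lem:key}
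\begin{equation}
\label{KPhi}
  K(u,t)=\la\Omega(t),I(\Phi_t(u))\ra,\qquad t\in\mR,\quad |t|<2R.
\end{equation}

For small $u$ the equation $K(u,t)=t$ has exactly one root with $|t|<R$. This root is our Hamiltonian:
\begin{equation}
\label{H}
  H(u)=K(u,H(u)).
\end{equation}
It is real-analytic and has the form (\ref{ham}). Differentiating (\ref{H}), we get
\begin{equation}
\label{dH}
  (1-\partial_tK)\,dH=d_uK\qquad\mbox{for } t=H(u).
\end{equation}

\section{The normal form converges}
\label{sec:nf}

\subsection{Formal aspect}

\begin{theo}
\label{theo:formal}
For any admissible sequence there is a real formal canonical transformation $\thet=\id+O_2$ such that $H\circ\thet=N_\Omega(I)$. If
\begin{equation}
\label{smooth}
  \sum_j\eps_j|k_j|^2\delta_j^{-p}<\infty\quad\mbox{for all } p\in\mN,
\end{equation}
then this equation also has a solution $\thet$ which is a canonical $C^\infty$ diffeomorphism of a neighborhood of the origin.
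\end{theo}

{\it Proof}. We have $X_\nu(\xi_\nu(u))=O_{|k_\nu|-1}(u)$ and $|k_\nu|\to\infty$. Hence each Taylor coefficient of $\Phi_t$ in $u$ is a rational function of $t$, regular at $t=0$. So $\Phi_t(u)$ defines a formal series in $(u,t)$. This series is canonical in $u$ and satisfies (\ref{KPhi}). Under condition (\ref{smooth}) the map $\Phi_t(u)$ is $C^\infty$ in the real variables $(u,t)$. The following argument, a form of Moser's homotopy method \cite{Moser}, applies both to formal series and to smooth germs.

The canonical maps $\Phi_t^\lambda(u)=\lambda^{-1}\Phi_t(\lambda u)$, $0\le\lambda\le1$, join $\id$ to $\Phi_t$. The vector field $(D\Phi_t^\lambda)^{-1}\partial_\lambda\Phi_t^\lambda$ has a Hamiltonian $\chi(u,t,\lambda)=O_3(u)$. Therefore the function $K^\lambda=\la\Omega(t),I\circ\Phi_t^\lambda\ra$ satisfies
\begin{equation}
\label{laxK}
  \partial_\lambda K^\lambda=\{\chi,K^\lambda\}.
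\end{equation}
Define $H^\lambda$ by $H^\lambda=K^\lambda(u,H^\lambda)$. Then $H^0=N_\Omega(I)$ and $H^1=H$. For $t=H^\lambda(u)$ we have
$$
  (1-\partial_tK^\lambda)\,\partial_\lambda H^\lambda=\partial_\lambda K^\lambda,\qquad
  (1-\partial_tK^\lambda)\,dH^\lambda=d_uK^\lambda .
$$
Together with (\ref{laxK}) this gives
$$
  \partial_\lambda H^\lambda=\{\chi,H^\lambda\}\big|_{t=H^\lambda}=\{F^\lambda,H^\lambda\},\qquad
  F^\lambda(u)=\chi(u,H^\lambda(u),\lambda)=O_3(u).
$$
The second equality holds because $\{H^\lambda,H^\lambda\}=0$. Let $\thet^\lambda$ be the flow of the nonautonomous Hamiltonian $-F^\lambda$. Then $\partial_\lambda(H^\lambda\circ\thet^\lambda)=0$, and we take $\thet=\thet^1$. \qed

\subsection{Invariant tori}

For small real $u$ we put
\begin{equation}
\label{J}
  J(u)=I\big(\Phi_{H(u)}(u)\big)=I(u)-i\sum_j\frac{\eps_j\delta_j\,r_j(u)}{H(u)-t_j}\,k_j .
\end{equation}
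By (\ref{N}), (\ref{KPhi}) and (\ref{H}) we have $H=N_\Omega(J)$. The map $u\mapsto\Phi_{H(u)}(u)$ is a homeomorphism between neighborhoods of the origin. Its inverse is $v\mapsto\Phi^{-1}_{N_\Omega(I(v))}(v)$. Hence the level sets of $J$ are the tori
$$
  T_c=\Phi_t^{-1}(\{I=c\}),\qquad t=N_\Omega(c).
$$
By (\ref{KPhi}) and (\ref{dH}) the torus $T_c$ is invariant. Up to a change of time, the motion on it is linear with the frequency vector $\Omega(t)$. In particular, the origin is Lyapunov stable.

\begin{lem}
\label{lem:tori}
If $\Omega$ is irrational, any continuous first integral of $H$ defined near the origin is constant on $T_c$ for all small $c$.
\end{lem}

{\it Proof}. The vector $\Omega(t)$ is resonant only for countably many $t$, and $\partial_IN_\Omega\ne0$. So for a dense set of $c$ the trajectories are dense in $T_c$. For other $c$ we use continuity. \qed

\section{The normalization diverges}
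\label{sec:main}

We say that $H$ has the normal form $N$ if $H\circ\thet=N$ for a real formal canonical $\thet=\id+O_2$. Two Hamiltonians are analytically (smoothly) conjugate if they differ by a real-analytic ($C^\infty$) canonical germ which fixes the origin. The three theorems below impose no arithmetic condition on $\omega$.

\begin{theo}
\label{theo:main}
Let $n\ge2$. Take any $b\in\mR^n$, not collinear to $\omega$, such that no nonzero integer vector is orthogonal to both $\omega$ and $b$. Then there is a real-analytic Hamiltonian (\ref{ham}) with the following properties.

(1) It has the convergent normal form
$$
  N=\frac{2H_2}{1+\sqrt{1-4H_2\la b,I\ra}}=H_2+H_2^2\la b,I\ra+\ldots
$$

(2) It is smoothly conjugate to $N$.

(3) Any first integral which is holomorphic near the origin has the form $g(H)$, where $g$ is a holomorphic germ.
\end{theo}

\begin{theo}
\label{theo:moduli}
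Let $\Omega$ be an irrational frequency curve which is not contained in the linear span of $\Omega(0)$ and $\Omega'(0)$. Then there is a continuum of real-analytic Hamiltonians (\ref{ham}) with the normal form $N_\Omega$, no two of which are analytically conjugate. All of them are smoothly conjugate to $N_\Omega$.
\end{theo}

For $n\ge3$ Theorem \ref{theo:moduli} applies to every curve $\Omega$ with linearly independent components, that is, to every $N_\Omega$ which is nondegenerate in the sense of R\"ussmann.

\begin{theo}
\label{theo:C2}
Let $n\ge3$. There are a curve $\Omega=\omega+ta+t^2b$ with linearly independent $\omega,a,b$ and a real-analytic Hamiltonian (\ref{ham}) with the convergent normal form $N_\Omega$ such that, for germs at the origin,

(1) any first integral $F$ of class $C^2$ satisfies $dF\wedge dH\equiv0$;

(2) any first integrals $F_1,F_2,F_3$ of class $C^1$ satisfy $dF_1\wedge dF_2\wedge dF_3\equiv0$.
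\end{theo}

At a resonance the normal form is not unique. The following corollary covers all possible choices.

\begin{cor}
\label{cor:div}
For the Hamiltonians of Theorems \ref{theo:main} and \ref{theo:C2} there is no holomorphic canonical germ $\thet$, $\thet(0)=0$, such that $\{H\circ\thet,H_2\}=0$.
\end{cor}

Indeed, otherwise $H_2\circ\thet^{-1}$ is a holomorphic integral. It equals $g(H)$ with $g(0)=0$ and $g'(0)\ne0$ (in the case of Theorem \ref{theo:C2} we use Lemma \ref{lem:gH}). Hence $g(N)$ is formally conjugate to $H_2$, and $X_{g(N)}$ acts semisimply on each space of jets. On the other hand, $X_{g(N)}$ is the sum of the semisimple operator $g'(0)X_{H_2}$ and a nilpotent operator which commutes with it. So the nilpotent term vanishes, and $g(N)=g'(0)H_2$. This is impossible because $\partial_IN$ is not everywhere collinear to $\omega$.

\begin{cor}
\label{cor:poly}
Let $n\ge3$ and let $\omega$ be nonresonant. There is a real-analytic Hamiltonian with the normal form $H_2+I_1I_n^2$ for which every normalizing transformation diverges.
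\end{cor}

{\it Proof}. The example of Theorem \ref{theo:main} is given by (\ref{H}), see Section \ref{sec:proof1}. Let $K$ and $H$ be the functions constructed there for the frequencies $\omega_1,\ldots,\omega_{n-1}$ and $b=(\omega_n^{-2},0,\ldots,0)$. We put
$$
  \widetilde H=K(u,-\omega_nI_n)+\omega_nI_n,\qquad u\in\mR^{2n-2}.
$$
By (\ref{laxK}) the formal flow of $-\chi(u,-\omega_nI_n,\lambda)$ reduces $\widetilde H$ to $H_2+I_1I_n^2$.

A convergent normalization would give an analytic integral $F=I_1+O_3$. Since $\omega$ is nonresonant, all formal integrals are series in the normalized actions. So they commute, and $\{F,I_n\}=0$. Thus $F=\widetilde F(u,-\omega_nI_n)$, where $\{\widetilde F(\cdot,t),K(\cdot,t)\}=0$. By (\ref{dH}) the function $\widetilde F(u,H(u))=I_1+O_3$ is an integral of $H$. This contradicts statement (3) of Theorem \ref{theo:main}. \qed

\section{Proof of Theorems \ref{theo:main} and \ref{theo:moduli}}
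\label{sec:proof1}

\subsection{The zero energy level}

In this section $\Omega$ is irrational and $t_j\to0$. Let $M$ be the germ of the complex hypersurface $\{H=0\}$. By (\ref{KPhi}) the map $\Phi_0$ sends $M$ to the cone $\{H_2=0\}$. Hence the set
$$
  M^\circ=\{u\in M:\ \mbox{all coordinates $z_l,w_l$ of $\Phi_0(u)$ are nonzero}\}
$$
is open and dense in $M$. We have $dH\ne0$ on $M^\circ$.

\begin{lem}
\label{lem:residue}
Let $S\subset\mN$ be an infinite set such that $\eps_j>0$ for $j\in S$. Suppose that

(a) $F(u,t)$ is holomorphic for $u\in D_\rho$ and $t\in\mC\setminus(\{0\}\cup\{t_j:j\notin S\})$;

(b) $F(\cdot,t)$ tends uniformly to a function $F_0=F(\cdot,0)$ as $t\to0$ in the set $\mR\cup\{t_j:j\in S\}$;

(c) for small real $u$ the function $F(u,H(u))$ is a first integral of $H$.

Then at all points of $M^\circ$ close to the origin the vector $X_{F_0}$ is annihilated by the forms
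$$
  \Phi_0^*dI_1,\ \ldots,\ \Phi_0^*dI_n,\quad \Phi_0^*\beta_\kappa,
$$
where $\kappa$ is any limit point of the sequence $k_j/|k_j|$, $j\in S$.
\end{lem}

{\it Proof}. We may assume that $\rho$ is small. Take a small real $u$ and put $t=H(u)$. By Lemma \ref{lem:tori} the function $F(\cdot,t)$ is constant on the torus through $u$. The fields $X_{I_l\circ\Phi_t}$ are tangent to this torus, so $\{F,I\circ\Phi_t\}(u)=0$. By (\ref{IPhi}) this means that
\begin{equation}
\label{FI}
  \{F,I\}(u,t)-i\sum_j\frac{\eps_j\delta_j\{F,r_j\}(u,t)}{t-t_j}\,k_j=0\qquad\mbox{for } t=H(u).
\end{equation}

The left-hand side is holomorphic in
$$
  U=\{u\in D_\rho:\ H(u)\ne0,\ H(u)\ne t_j\mbox{ for all } j\}.
$$
The set $U$ is connected, because it is the complement of a proper analytic subset in the connected manifold $D_\rho\setminus\{H=0\}$. Hence (\ref{FI}) holds everywhere in $U$. For $j\in S$ we multiply (\ref{FI}) by $H-t_j$ and let $H\to t_j$. We obtain
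\begin{equation}
\label{Fr}
  \{F(\cdot,t_j),r_j\}=0\quad\mbox{on}\quad D_\rho\cap\{H=t_j\}.
\end{equation}

Now take $u\in M^\circ\cap D_\rho$. Since $dH(u)\ne0$, the point $u$ is a limit of points of $U$ at which $H$ is real. Passing to the limit in (\ref{FI}), we get $\{F_0,I\circ\Phi_0\}(u)=0$.

For the same reason there are points $u_j\to u$ with $H(u_j)=t_j$. By Lemma \ref{lem:xi} we have $\xi_j\to\Phi_0$, so $r_j(u_j)\ne0$ for large $j$. By (\ref{Fr}) the vector $X_{F(\cdot,t_j)}(u_j)$ is annihilated by
$$
  \frac{dr_j}{|k_j|\,r_j}=\xi_j^*\beta_{k_j/|k_j|}.
$$
Along a subsequence in $S$ these forms tend to $\Phi_0^*\beta_\kappa$ uniformly near $u$. By (b) the vectors tend to $X_{F_0}(u)$. \qed

\subsection{Proof of Theorem \ref{theo:main}}

The curve $\Omega=\omega+t^2b$ is irrational, and $N_\Omega$ is the function $N$ from statement (1). Since $b$ is not collinear to $\omega$, the hyperplane $\omega^\perp$ has a basis $\kappa^1,\ldots,\kappa^{n-1}$ with $\la\kappa^s,b\ra=1$. Then $\la\kappa^s,\Omega(t)\ra=t^2$.

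By Lemma \ref{lem:nonreal} we can choose $k_j$ and $t_j\to0$ inductively so that (\ref{res}) and the first two conditions in (\ref{adm}) hold, and each $\kappa^s/|\kappa^s|$ is a limit point of $k_j/|k_j|$. We put
\begin{equation}
\label{eps}
  \eps_j=2^{-j-5}|k_j|^{-2}e^{-1/\delta_j},\qquad j\in\mN.
\end{equation}
The resulting sequence is admissible and satisfies (\ref{smooth}). Statements (1) and (2) follow from Theorem \ref{theo:formal}.

Let $F$ be a holomorphic first integral. We apply Lemma \ref{lem:residue} with $S=\mN$ to $F$ and to $H$, regarded as functions independent of $t$. By (\ref{beta}) the $2n-1$ forms $\Phi_0^*dI_l$, $\Phi_0^*\beta_{\kappa^s}$ are linearly independent on $M^\circ$. They annihilate both $X_F$ and $X_H$. Hence $dF\wedge dH=0$ on $M^\circ$, and by continuity on $M$. Statement (3) now follows from Lemma \ref{lem:gH}. \qed

\subsection{Proof of Theorem \ref{theo:moduli}}

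By assumption there is $\kappa\in\mR^n$ with $\la\kappa,\Omega(t)\ra=t^p+O(t^{p+1})$, $p\ge2$. Lemma \ref{lem:nonreal} and formula (\ref{eps}) give an admissible sequence with $t_j\to0$.

For $A\subset\mN$ replace $\eps_j$ by zero if $|j|\notin A$. We denote the corresponding objects by $H^A$, $\Phi_t^A$, $\xi_j^A$, $M_A^\circ$. By Theorem \ref{theo:formal} each $H^A$ has the normal form $N_\Omega$ and is smoothly conjugate to it. There is a continuum of subsets of $\mN$ with pairwise infinite symmetric differences. So it is enough to show that $H^A$ and $H^B$ are not analytically conjugate if $S=A\setminus B$ is infinite.

Suppose that $H^A=H^B\circ\thet$ with an analytic canonical $\thet$. Using the series (\ref{Phi}) for complex $t$, we put
$$
  F^l(u,t)=I_l\big(\Phi_t^B(\thet(u))\big),\qquad l=1,\ldots,n.
$$
For $j\in S$ the map $\Phi_t^B$ is regular at $t_j$, and $\Phi^B_{t_j}=\xi_j^B\to\Phi_0^B$. Hence the functions $F^l$ satisfy the conditions of Lemma \ref{lem:residue} for the Hamiltonian $H^A$.

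Take a point of $M_A^\circ\cap\thet^{-1}(M_B^\circ)$ close to the origin. At this point the $n$ vectors $X_{F_0^l}$ are linearly independent. By Lemma \ref{lem:residue} and (\ref{beta}) they are annihilated by $n+1$ independent forms. This is impossible in $\mC^{2n}$. \qed

\section{Proof of Theorem \ref{theo:C2}}
\label{sec:proof2}

\subsection{Poles near the real axis}

Now we let the poles accumulate to a whole real interval. For $\Omega=\omega+ta+t^2b$ with linearly independent $\omega,a,b$ we put
$$
  \calK(\tau)=\{\kappa\in\mR^n:\ \la\kappa,\Omega(t)\ra\equiv(t-\tau)^2\},\qquad\tau\in\mR.
$$
This set spans the orthogonal complement of the vectors $\Omega(\tau),\Omega'(\tau)$.

By Lemma \ref{lem:baire} we can choose an irrational curve of this form and integer vectors $k_j$ such that
\begin{gather}
\label{kq}
  \la k_j,\Omega(t)\ra=q_j\big((t-\tau_j)^2+\delta_j^2\big),\qquad q_j>0,\quad |\tau_j|<1/2,\\
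\label{fast}
  10\le|k_1|<|k_2|<\ldots,\qquad 0<\delta_j<e^{-|k_j|^2},\qquad \delta_{j+1}\le\delta_j^{10},
\end{gather}
and the following density condition holds.
\smallskip

{\bf (D)} Any pair $(\tau,\kappa)$ with $0<|\tau|<1/2$ and $\kappa\in\calK(\tau)$ is a limit point of the sequence $(\tau_j,\kappa_j)$, where $\kappa_j=k_j/q_j$.
\smallskip

We take $R=1$, $t_j=\tau_j+i\delta_j$ and $\eps_j=\delta_j^{1/2}$. This sequence is admissible. By Theorem \ref{theo:formal} the Hamiltonian (\ref{H}) has the normal form $N_\Omega$.

\subsection{Variation of the tori}

We call a small real point $u_*$ {\it regular} if $\tau=H(u_*)\ne0$ and all components of $c_*=J(u_*)$ are positive. Regular points form an open dense set near the origin. Fix such a point and a vector $\kappa\in\calK(\tau)$. Below $j\to\infty$ along a subsequence on which $(\tau_j,\kappa_j)\to(\tau,\kappa)$.

\begin{lem}
\label{lem:points}
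There are real points $u_j^\pm\to u_*$ and a constant $C$ such that for large $j$
$$
  H(u_j^\pm)=\tau_j,\quad J(u_j^+)=J(u_j^-),\quad
  r_j(u_j^\pm)=\pm i\rho_j^\pm,\quad e^{-C|k_j|}\le\rho_j^\pm\le1 .
$$
\end{lem}

{\it Proof}. The coordinates $z_l,w_l$ of $\Phi_\tau(u_*)$ are nonzero, and $\xi_j\to\Phi_\tau$. Hence $|r_j|\ge e^{-C|k_j|}$ in a fixed neighborhood of $u_*$.

Let $Y_j$ be the Hamiltonian vector field of $\la\kappa,I\circ\Phi_{\tau_j}\ra$. It is real and tangent to the tori on the level $H=\tau_j$. Uniformly near $u_*$ we have
$$
  \frac{Y_jr_j}{q_jr_j}=(\xi_j^*\beta_{\kappa_j})(Y_j)\longrightarrow
  \beta_\kappa(X_{\la\kappa,I\ra})=i\la\kappa,\kappa\ra\ne0 .
$$
Since $dH(u_*)\ne0$, there are real points $u_j\to u_*$ with $H(u_j)=\tau_j$. Along the trajectory of $Y_j$ through $u_j$ the argument of $r_j$ makes a full turn in time $O(1/q_j)$, and $q_j\to\infty$. We choose $u_j^\pm$ on this piece of the trajectory. \qed

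Take any $C^2$ coordinate system near $u_*$ whose first coordinate is $H$. Let $\gamma_j^\pm(t)$ be the curves through $u_j^\pm$ on which $H=t$ and the other coordinates are constant. We put
$$
  \Delta_j(t)=J(\gamma_j^+(t))-J(\gamma_j^-(t)).
$$

\begin{lem}
\label{lem:Delta}
For $t=\tau_j+\delta_js$, $-1\le s\le1$, we have
\begin{equation}
\label{Delta}
  \Delta_j(t)=B_j(t)+\alpha_j\Big(\frac{2s}{1+s^2}+o(1)\Big)\kappa_j+O(\delta_j^4).
\end{equation}
Here the term $o(1)$ is scalar, $\alpha_j=\delta_j^{1/2+o(1)}$, and $\|B_j\|_{C^2}=O(\delta_j^{-1/5})$.
\end{lem}

{\it Proof}. By the Cauchy estimates the first and second derivatives of $r_\nu$ are bounded near $u_*$ uniformly in $\nu$. We split (\ref{J}) into three parts.

The term $I(u)$ and the terms with $|\nu|<j$ form a function whose $C^2$ norm is $O(\delta_{j-1}^{-2})=O(\delta_j^{-1/5})$. They produce $B_j$.

By (\ref{fast}) the terms with $|\nu|>j$ contribute $O\big(\sum_{\nu>j}\eps_\nu|k_\nu|\big)=O(\delta_j^4)$.

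The sum of the terms with $\nu=\pm j$ is $2\eps_jq_j\im\big(r_j/(s-i)\big)\kappa_j$. On our curves $r_j=\pm i\rho_j^\pm+O(\delta_j)$. By (\ref{fast}) we have $|k_j|=o(\ln\delta_j^{-1})$. Hence $\rho_j^\pm$ and $q_j$ are $\delta_j^{o(1)}$. This gives the middle term of (\ref{Delta}) with $\alpha_j=\eps_jq_j(\rho_j^++\rho_j^-)$. \qed

\subsection{Integrals of class $C^1$}

Let $F$ be a real first integral of class $C^1$. Let $v(c)$ be the real point with $z_l=w_l=\sqrt{c_l}$. For $(t,c)$ close to $(\tau,c_*)$ we put
$$
  G_t(c)=F\big(\Phi_t^{-1}(v(c))\big).
$$
The gradient $\partial_cG_t(c)$ is continuous in $(t,c)$. By Lemma \ref{lem:tori}
\begin{equation}
\label{FG}
  F=G_t(J)=G_t(I\circ\Phi_t)\quad\mbox{on the level } H=t .
\end{equation}

Take $t=\tau_j+\delta_j$. Since $\Delta_j(\tau_j)=0$, Lemma \ref{lem:Delta} gives
$$
  \Delta_j(t)=\alpha_j(1+o(1))\kappa_j+O(\delta_j^{4/5})=\alpha_j(\kappa+o(1)).
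$$
Therefore by (\ref{FG})
$$
  F(\gamma_j^+(t))-F(\gamma_j^-(t))=\alpha_j\big(\la\partial_cG_\tau(c_*),\kappa\ra+o(1)\big).
$$
The left-hand side is $O(\delta_j)=o(\alpha_j)$, because $F(u_j^+)=F(u_j^-)$. Hence $\partial_cG_\tau(c_*)$ is orthogonal to $\kappa$.

This holds for all $\kappa\in\calK(\tau)$ and at all regular points. So there are continuous functions $\mu_0,\mu_1$ such that
\begin{equation}
\label{grad}
  \partial_cG_t(c)=\mu_0(c)\,\Omega(t)+\mu_1(c)\,\Omega'(t)\qquad\mbox{for } t=N_\Omega(c).
\end{equation}
By (\ref{FG}), at the point $u_*$ we have
\begin{equation}
\label{dF}
  dF\equiv\mu_1(c_*)\,d\la\Omega'(\tau),I\circ\Phi_\tau\ra\pmod{dH}.
\end{equation}
Thus $dF(u_*)$ lies in a two-dimensional space which does not depend on $F$. Since regular points are dense, this proves statement (2).

\subsection{Integrals of class $C^2$}

Suppose that $F\in C^2$ and $dF\wedge dH\ne0$ at a regular point $u_*$. Then $\mu_1(c_*)\ne0$ by (\ref{dF}). We choose the coordinate system which defines $\gamma_j^\pm$ so that its second coordinate is $F$. Then $F(\gamma_j^+(t))=F(\gamma_j^-(t))$.

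The segment with the ends $J(\gamma_j^\pm(t))$ lies in the hyperplane $\la\Omega(t),c\ra=t$. So (\ref{grad}) holds on it, with $\mu_1\ne0$. The function $G_t$ takes equal values at the ends of the segment. By the mean value theorem
\begin{equation}
\label{zero}
  \la\Omega'(t),\Delta_j(t)\ra=0,\qquad |t-\tau_j|\le\delta_j .
\end{equation}

By (\ref{kq}) we have $\la\Omega'(t),\kappa_j\ra=2\delta_js$ for $t=\tau_j+\delta_js$. Substituting (\ref{Delta}) into (\ref{zero}), we obtain
$$
  \la\Omega'(t),B_j(t)\ra+\alpha_j\delta_j\Big(\frac{4s^2}{1+s^2}+o(1)\Big)=O(\delta_j^4).
$$
Take the second difference of this equation at the points $s=-1,0,1$. The first term contributes $O(\delta_j^{2-1/5})$. Hence
$$
  \alpha_j\delta_j\,(4+o(1))=O(\delta_j^{9/5}).
$$
This contradicts the estimate $\alpha_j\delta_j=\delta_j^{3/2+o(1)}$. So $dF\wedge dH=0$ at all regular points, and statement (1) follows by continuity. \qed

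\begin{rem}
In this example one cannot replace $C^2$ by $C^1$ in statement (1). By (\ref{J}) and (\ref{kq}) the $j$-th term of the integral $\la\Omega'(H),J\ra$ has $C^1$ norm $O(\eps_j|k_j|)$. Hence this integral belongs to $C^1$. It is not constant on the energy levels.
\end{rem}

\section{Technical part}
\label{sec:tech}

\subsection{Non-real resonances}

\begin{lem}
\label{lem:nonreal}
Suppose that $\kappa\in\mR^n$ and $\la\kappa,\Omega(t)\ra=t^p+O(t^{p+1})$, $p\ge2$. Then the equation $\la k,\Omega(t)\ra=0$ has solutions $k\in\mZ^n$, $\im t>0$, for which $|t|$, $1/|k|$, and the distance between $k/|k|$ and $\kappa/|\kappa|$ are arbitrarily small.
\end{lem}

{\it Proof}. Take $e\in\mR^n$ with $\la e,\omega\ra=1$. Then $\la\kappa,\Omega\ra/\la e,\Omega\ra=\ph^p$, where $\ph(t)=t+O(t^2)$ is holomorphic. For small $s>0$ the point $\ph^{-1}(se^{i\pi/p})$ lies in the upper half-plane. It is an isolated zero of the function $\la\kappa+s^pe,\Omega\ra$. By Rouch\'e's theorem this zero persists if we replace $\kappa+s^pe$ by a close rational vector. We take for $k$ a large positive integer multiple of this vector which belongs to $\mZ^n$. \qed

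\begin{lem}
\label{lem:baire}
Let $n\ge3$. For a residual set of $(a,b)\in\mR^{2n}$ the vectors $\omega,a,b$ are linearly independent, the curve $\Omega=\omega+ta+t^2b$ is irrational, and there is a sequence $k_j$ which satisfies (\ref{kq}), (\ref{fast}) and {\bf (D)}.
\end{lem}

{\it Proof}. The first two properties are obviously generic. Let $V\subset\mR\times\mR^n$ be an open ball with rational center and radius, and let $p\in\mN$. Let $\calO_{V,p}$ be the set of pairs $(a,b)$ for which some $k\in\mZ^n$, $|k|\ge p$, satisfies
$$
  \la k,\Omega(t)\ra=q\big((t-\tau')^2+\delta^2\big),\qquad
  q>0,\quad 0<\delta<e^{-|k|^2},\quad (\tau',k/q)\in V .
$$
This set is open, so its boundary is nowhere dense. We take $(a,b)$ outside all these boundaries.

Suppose that $V$ contains a pair $(\tau,\kappa)$ with $\tau\ne0$ and $\kappa\in\calK(\tau)$. We claim that $(a,b)\in\calO_{V,p}$ for all $p$. We have
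$$
  \la\kappa,\omega\ra=\tau^2,\qquad \la\kappa,a\ra=-2\tau,\qquad \la\kappa,b\ra=1 .
$$
Take a rational vector $\kappa'=k/q$ close to $\kappa$, with $q>0$ and $|k|\ge p$. Take a small positive $\delta<e^{-|k|^2}$. Since $\tau\ne0$, the equation $\tau'^2+\delta^2=\la\kappa',\omega\ra$ has a root $\tau'$ close to $\tau$. Small shifts of $a$ and $b$ in the direction $\kappa'$ give $\la\kappa',a'\ra=-2\tau'$ and $\la\kappa',b'\ra=1$. Then $(a',b')\in\calO_{V,p}$. Thus $(a,b)$ lies in the closure of $\calO_{V,p}$. It is not a boundary point, and the claim follows.

Now list all the balls $V\subset\{|\tau|<1/2\}$ which contain such a pair, each of them infinitely many times. We choose $k_j$ by applying the claim to the $j$-th ball, with $p$ so large that (\ref{fast}) holds. \qed

\subsection{Functions of the energy}

\begin{lem}
\label{lem:gH}
Suppose that every holomorphic first integral $F$ of the germ (\ref{ham}) satisfies $dF\wedge dH=0$ on the complex hypersurface $\{H=0\}$. Then every such integral has the form $g(H)$ with a holomorphic germ $g$.
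\end{lem}

{\it Proof}. By the Morse lemma $H$ is a nondegenerate quadratic form in some holomorphic coordinates. The function $F$ is constant along the generators of the cone $\{H=0\}$. The form $H$ is irreducible. Hence $F=F(0)+HF_1$, where $F_1$ is again a holomorphic first integral. Repeating this argument, we get $F=g(H)$ with a formal series $g$. Restriction to a line on which $H=s^2$ shows that $g$ converges. \qed

\end{document}
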